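\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\dlog}{\mathrm{dlog}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{SYZ fibrations over arbitrary non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

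\begin{abstract}
Let $X$ be a maximally degenerate projective Calabi-Yau variety over a complete non-archimedean field. We allow any characteristic and residue characteristic, and the valuation need not be discrete. We prove that, after a finite extension of the field, the analytification of $X$ retracts onto its essential skeleton by a map that is an affinoid torus fibration outside a polyhedron of codimension two. Nicaise, Xu and Yu obtained such fibrations for Laurent series in characteristic zero, from minimal dlt-models. Our construction needs neither minimal models nor semistable reduction.
\end{abstract}

\maketitle

\section{Introduction}

\sss The conjecture of Strominger, Yau and Zaslow \cite{SYZ} says that a complex Calabi-Yau manifold close to a maximal degeneration is fibered in special Lagrangian tori, with singular fibers over a subset of codimension two. Kontsevich and Soibelman \cite{KS} proposed a counterpart for a Calabi-Yau variety $X$ over a non-archimedean field. The base is now a subset of the Berkovich space $X^{\an}$, the essential skeleton $\Sk(X)$, and the tori are affinoid.

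\sss Let $k$ be algebraically closed of characteristic zero. Over $k(\!(t)\!)$, the essential skeleton is the dual complex of a minimal dlt-model \cite{MN,NX}. Nicaise, Xu and Yu \cite[Theorem 6.1]{NXY} proved that, if $X$ is projective and maximally degenerate and has a good minimal dlt-model with reduced special fiber, then the associated retraction $X^{\an}\to\Sk(X)$ is an affinoid torus fibration outside the faces of codimension $\geq 2$. The minimal model program over $k[\![t]\!]$ has since been developed in \cite{LM}. The local analysis was extended to higher-dimensional toric strata in \cite{MPS}, and fibrations with smaller discriminants were found for complete intersections in \cite{PS,Ya}.

These results all concern discrete valuations in equal characteristic zero. Over a $p$-adic field, neither semistable reduction nor the existence of minimal models is known in general. If the valuation is not discrete, the models are not even Noetherian. To our knowledge, SYZ fibrations over such fields have appeared only in special cases, such as abelian varieties \cite[\S6.5]{Be90}.

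\sss In this paper we remove all the assumptions on the field and on models. Let $X$ be a projective Calabi-Yau variety of dimension $n$ over any complete non-archimedean field. We call $X$ \emph{maximally degenerate} if $H^n(X^{\an},\Z)\neq0$ over the completed algebraic closure. Our main result, Theorem \ref{thm:main}, states that after a finite extension of the field \emph{the essential skeleton of such a variety is a closed $n$-dimensional pseudomanifold, and there is a continuous retraction $X^{\an}\to\Sk(X)$ that is an affinoid torus fibration outside the cells of codimension $\geq2$}.

The hypothesis is necessary, because a space that retracts onto a closed $n$-dimensional pseudomanifold has non-zero $H^n$. It holds for the varieties considered in \cite{NXY} (Remark \ref{rem:ss}). Over a local field, it holds whenever the monodromy on the $\ell$-adic cohomology has a Jordan block of size $n+1$, since $H^n(X^{\an},\Q_\ell)$ is the part of weight zero \cite{Be00}. We do not prove that our retraction is homotopic to the identity, which is known over $k(\!(t)\!)$. Like the retractions in \cite{NXY}, it depends on choices, and we do not compare the two constructions.

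\sss We work with sections of an ample line bundle instead of models. The basic input is an extension theorem for top forms (Theorem \ref{thm:ext}). It follows from Andr\'e's theorem on big Cohen--Macaulay algebras \cite{An}, by the argument of Hochster and Huneke for the vanishing of maps of Tor \cite{HH}. It produces sections that are as small as possible along the whole skeleton (Proposition \ref{prop:theta}). These are a partial substitute for the valuatively independent bases that Blum and Liu \cite{BL} constructed over $k(\!(t)\!)$ with the minimal model program. The central step is to show that ratios of these sections continue a small torus chart over a large part of the skeleton (Proposition \ref{prop:long}). This yields both the retraction and its structure in codimension one.

\subsection*{Preliminaries and notation}

\sss We fix an algebraically closed field $K$, complete for a non-trivial non-archimedean absolute value, with valuation ring $K^\circ$ and residue field $k$. (Over a trivially valued field $X^{\an}$ is contractible, so nothing is lost.) We write $\trop\colon\mathbb{G}_m^{n,\an}\to\R^n$ for the map $(\log|z_j|)_j$. A point of $\R^n$ is \emph{rational} if its coordinates lie in $\log|K^*|$. A hyperplane or polyhedron is rational if it is defined by affine functions with integral slopes and constant terms in $\log|K^*|$. An \emph{affinoid torus fibration} is a map that is isomorphic to $\trop$ locally on the base.

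\sss Throughout, $X$ is a smooth connected projective $K$-variety of dimension $n\geq1$, with function field $F$ and a nowhere vanishing $n$-form $\omega$. We will use the stability theorem \cite{Ku}: the field $K(z_1,\ldots,z_n)$ is defectless for every monomial Krull valuation that extends the valuation of $K$.

A point $v\in X^{\an}$ is \emph{divisorial} if it is a valuation on $F$ whose residue field has transcendence degree $n$ over $k$. Such points are dense. Lift a separating transcendence basis of the residue field to $t_1,\ldots,t_n\in F$. By stability, the valuation ring of $v$ is essentially \'etale over $K^\circ[t]$. Hence finite-dimensional subspaces of $F$ have orthonormal bases at $v$, and the formula $\|f\,\dlog t\|_v=|f(v)|$, where $\dlog t=\bigwedge_j dt_j/t_j$, does not depend on $t$. This is the K\"ahler norm of \cite{Te16}. In the spirit of \cite{KS,MN}, we define $\Sk(X)$ as the closure of the set of divisorial points where $\|\omega\|$ attains its supremum over all divisorial points.

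\sss Let $L$ be a very ample line bundle, and set $R_m=H^0(X,L^m)$ and $R=\bigoplus_m R_m$. By a \emph{section} we mean a non-zero element of some $R_m$ with $m>0$. A \emph{lift} of $x\in X^{\an}$ is a norm on the fiber of $L$ at $x$; it gives a meaning to $|s(x)|$. A \emph{metric} is a function $\varphi$ on lifted points that increases by $c$ when the norm is multiplied by $e^c$. For $s\in R_m$, the function $|s|_\varphi=|s|e^{-m\varphi}$ does not depend on the lift. A \emph{Fubini--Study metric} has the form $\frac1m\log\max_i|s_i|$, for finitely many $s_i\in R_m$ without common zero. A \emph{$\Q$-section} is a function $\sum_j\beta_j\log|s_j|$, where the $s_j$ are sections and $\beta_j\in\Q_{>0}$.

\section{Toric charts and an extension theorem}

\sss A \emph{toric chart} is an open subset $W\subset X^{\an}$, together with rational functions $z_1,\ldots,z_n$ that map $W$ isomorphically onto $\trop^{-1}(\Omega)$ for a non-empty convex open $\Omega\subset\R^n$. We identify $\Omega$ with the set of Gauss points in $W$ and call it the \emph{skeleton} of $W$. The projection $r\colon W\to\Omega$ is proper. To \emph{shrink} $W$ is to make $\Omega$ smaller.

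A non-zero analytic function on $W$ is a Laurent series $f=\sum a_ez^e$, and $\log|f(p)|=\max_e(\log|a_e|+\la p,e\ra)$ is convex on $\Omega$. We say that $f$ is \emph{dominated} by $z^e$ at $p$ if the maximum is attained only at $e$. The function $f$ is a unit if and only if $\log|f|$ is affine on $\Omega$. It is then dominated everywhere by the same $z^e$, and we call $e$ its \emph{exponent}. The rational points of $\Omega$ are divisorial, and $\|\dlog z\|=1$ at these points. We denote by $\alpha_W$ the exponent of the unit $\omega/\dlog z$, and we call $W$ \emph{essential} if $\alpha_W=0$.

We will use two standard facts. Multiplying the $z_j$ by rational functions $1+f_j$ with $|f_j|<1$ on $W$ gives new coordinates with the same map $r$. And a right inverse, over an open subset, of a morphism between smooth $n$-dimensional spaces is an open immersion.

\begin{lemma}\label{lem:generic}
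Let $U\subset X$ be a dense open subscheme and let $z\colon U\to\mathbb{G}_m^n$ be dominant. There is a finite union of rational hyperplanes in $\R^n$ with the following property. For each component $B$ of its complement, $(\trop\circ z)^{-1}(B)$ is a finite disjoint union of toric charts, whose skeleta map to $B$ by affine isomorphisms.
\end{lemma}
\begin{proof}
The tropicalization of a proper subvariety of the torus lies in finitely many rational hyperplanes. So we may assume that $z$ is finite and flat over an open subscheme of the torus.

Consider the group orders $\mathfrak b$ on $\log|K^*|\oplus\Z^n$ that extend the order on $\log|K^*|$. They form a compact space, with a basis of open sets given by finite systems of strict inequalities. Such a system holds at some $\mathfrak b$ if and only if it defines a non-empty open polyhedron in $\R^n$, which we then call a neighbourhood of $\mathfrak b$. By compactness, it suffices to prove the assertion over one neighbourhood of each $\mathfrak b$.

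The order $\mathfrak b$ defines a monomial valuation on $K(z)$ with residue field $k$. Let $w_1,\ldots,w_l$ be its extensions to $F$. By stability, their ramification indices $e_i$ add up to $[F:K(z)]$. Choose $y_1,\ldots,y_n\in F$ whose values at $w_i$ form a basis of the value group modulo $|K^*|$. By stability again, $w_i$ has local degree one over $K(y)$. Let $O$ be the valuation ring of $K(y)$. Choose $h\in F$ that lies in the maximal ideal of $w_i$ and is a unit for the other valuations above $O$. The reduction of its characteristic polynomial $Q\in O[T]$ has $0$ as a simple root. So $F=K(y)(h)$, and the valuation ring of $w_i$ is a localization of $O[h]$.

Any finite set of Laurent polynomials in $y$ is dominated by its leading terms for $w_i$ on a neighbourhood $\Omega_i$ of the order defined by $w_i$. For small $\Omega_i$, Hensel's lemma for $Q$ therefore gives a toric chart $W_i\subset U^{\an}$ with coordinates $y$, on which $|h|<1$. Writing elements as quotients of polynomials in $h$ over $O$, we see that finitely many inequalities $|f|<1$ that hold at $w_i$ also hold on $W_i$, after shrinking. Thus we can arrange that the $W_i$ are disjoint, that the exponents of $z_1,\ldots,z_n$ on $W_i$ span a lattice of index $e_i$, and that all the $\Omega_i$ map onto one neighbourhood $B$ of $\mathfrak b$. Then $W_i$ is open and closed in $(\trop\circ z)^{-1}(B)$, and has degree at least $e_i$ over $\trop^{-1}(B)$. Hence the $W_i$ exhaust the preimage.
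\end{proof}

\sss A chart is \emph{framed} if we are also given a rational section $z_0$ of $L$ that trivializes $L$ on $W$. Every chart can be framed after shrinking. Set $M=\Z^{n+1}$, with basis $e_0,\ldots,e_n$, graded by the coefficient of $e_0$. An element $s\in R_m$ has an expansion $\sum a_uz^u$ over the $u\in M$ of degree $m$. The map $r=(\log|z_j|)_{j\geq0}$ sends lifted points of $W$ to the lifted skeleton $\widetilde\Omega=\R\times\Omega$. We have $|s(x)|\leq|s(r(x))|$, with equality if $s$ is dominated by a monomial at $r(x)$. We denote by $\fc_W\subset M_\R$ the interior of the convex cone spanned by the exponents of the sections that do not vanish on $W$.

\begin{lemma}\label{lem:tor}
Let $P=K^\circ[t_0,\ldots,t_n]$, with $\deg t_i>0$, and let $A\supset P$ be a graded domain that is finite and finitely presented over $P$. Let $B$ be a positively graded normal affine semigroup ring over $k$, and let $\pi\colon A\to B$ be a morphism of graded $K^\circ$-algebras. Then $\pi=\sum_ib_i\lambda_i$ for finitely many $b_i\in B$ and $P$-linear maps $\lambda_i\colon A\to P$.
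\end{lemma}
\begin{proof}
By de Jong's theorem, $K^\circ$ is a filtered union of regular Noetherian subrings $O$; see \cite[\S4.2]{AD}. Let $A_O\subset A$ be the $O[t]$-algebra generated by a fixed finite set of homogeneous generators of $A$. For large $O$, it is finite over $O[t]$ and $A=A_O\otimes_OK^\circ$. The completion $\widehat B$ at the vertex is a direct summand of a power series ring $k[\![y]\!]$, through the embedding given by the facets of the cone.

Let $P_0$ be the completion of $O[t]$ at the prime below the maximal ideal of $k[\![y]\!]$. Let $A_0$ be the quotient of $A_O\otimes_{O[t]}P_0$ by a minimal prime that lies in the kernel of the map to $k[\![y]\!]$. Since this tensor product is torsion free over $P_0$, the ring $A_0$ is a complete local domain and a finite extension of $P_0$. By \cite{An} (and \cite{HH} in equal characteristic), every local morphism of complete Noetherian local domains extends to a morphism between big Cohen--Macaulay algebras. Let $\mathcal B\to\mathcal B'$ be such an extension of $A_0\to k[\![y]\!]$.

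Big Cohen--Macaulay algebras over regular local rings are faithfully flat. Thus $\mathcal B$ is flat over $O[t]$, and the map $k[\![y]\!]\to\mathcal B'$ is pure, hence split because $k[\![y]\!]$ is complete. So the $O[t]$-linear map $A_O\to\widehat B$ factors through a flat module, and therefore through a finite free module. This gives an expression $\sum b_i\lambda_i$ with $b_i\in\widehat B$. We may take the $\lambda_i$ homogeneous and replace each $b_i$ by its component of degree $-\deg\lambda_i$. It remains to extend scalars to $K^\circ$.
\end{proof}

\begin{theorem}\label{thm:ext}
Let $W$ be a framed chart, and let $u\in\fc_W\cap M$ have degree $m$. Let $\psi$ be a $\Q$-section that equals $\log|z^u|$ on a non-empty open subset of $\widetilde\Omega$. Let $V$ be a finite set of divisorial points, and let $\eps>0$. Then there is $s\in R_m$ such that the coefficient of $z^u\dlog z$ in $s\omega$ equals $1$, and
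$$\log|s(v)|+\log\|\omega\|_v\leq\psi(v)+\eps\qquad\text{for all }v\in V.$$
\end{theorem}
\begin{proof}
Write $\psi=\sum\beta_j\log|s_j|$. By convexity, we may shrink $W$ and rescale the $s_j$ so that $|s_j|=|z^{u_j}|$ on $\widetilde\Omega$. As $u\in\fc_W$, there is a $\Q$-section $\psi'$ of this kind whose exponents span $M_\R$. Replacing $\psi$ by $(1-\delta)\psi+\delta\psi'$ for a small $\delta$, we may assume that the $u_j$ span $M_\R$.

We first construct a model. Choose a finite set $H$ of sections of one degree such that, for each $v\in V$, the ratios of the elements of $H$ that are largest at $v$ include $n$ functions with algebraically independent residues. This is possible for a single $v$, and for several points we take products. Choose a rational point $x\in\widetilde\Omega$ at which each element of $H$ is dominated by a monomial. After rescaling, we may assume that $x=0$ and $\max_{H}|h(x)|=1$.

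For $\delta>0$ and a divisible integer $q$, let $T$ be the set of products $h\prod s_j^{i_j}$ with $h\in H$, $\sum i_j\deg s_j=qm$ and $|i_j-q\beta_j|\leq\delta q$. They have a common degree $D$. Add to $T$ a basis of $R_D$, scaled so as to be smaller than all these products at $x$ and on $V$. The reductions at $x$ of the elements of $T$ are zero or monomials. Let $\mathfrak d$ be the cone spanned by their exponents. If $\delta$ is small and $q$ is then large, $u$ lies in the interior of $\mathfrak d$, and
$$\frac mD\log\max_{f\in T}|f(v)|\leq\psi(v)+\eps\qquad(v\in V).$$
Lift each $v\in V$ so that the left hand side vanishes. Extend $x$ and the points of $V$ to valuations on $R$ by taking the maximum over homogeneous components.

The graded pieces of $K^\circ[T]\subset R$ are free, so that its special fiber has dimension $n+1$. Lifting a homogeneous system of parameters, we obtain a polynomial ring $P=K^\circ[t_0,\ldots,t_n]$ over which $K^\circ[T]$ is finite. Let $A$ be the integral closure of $P$ in $R$. Then $A\otimes K=R$. By the Grauert--Remmert finiteness theorem, $A$ is finite and finitely presented over $P$ and has reduced special fiber; see \cite[\S6.4]{BGR} and \cite[3.5.5]{Te10}. At $x$ and at each $v\in V$, the residues of $T$ have transcendence degree $n+1$. So these valuations extend the Gauss valuation of $P$, and their valuation rings are local rings of $A$ at generic points of the special fiber. At all such generic points, $A$ is smooth over $K^\circ$. Reduction at $x$ defines a morphism $\pi$ from $A$ to the normal ring $B=k[\mathfrak d\cap M]$, which is finite over $k[t]$.

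Now we use duality. For a finite flat morphism $Y'\to Y$ of smooth schemes over a base, the trace identifies top forms on $Y'$ with $\mathcal O_Y$-linear maps $\mathcal O_{Y'}\to\omega_Y$, compatibly with base change \cite[III.8]{Ha}. Since $u$ is interior to $\mathfrak d$, the form $\bar\theta=z^u\,\dlog z_0\wedge\dlog z$ is regular on the smooth locus of $\Spec B$. So $b\mapsto\mathrm{Tr}(b\bar\theta)/dt$ is a $k[t]$-linear map $\bar\lambda\colon B\to k[t]$. By Lemma \ref{lem:tor}, the map $\bar\lambda\circ\pi$ lifts to a $P$-linear map $A\to P$. This lift corresponds to a top form $\theta$ on the smooth locus of $\Spec R$. The form $\theta$ is integral at all the generic points of the special fiber of $A$, and it reduces to $\bar\theta$ at $x$. Write its component of degree $m$ as $s\,\dlog z_0\wedge\omega$ with $s\in R_m$. Then $|s(v)|\,\|\omega\|_v\leq1$ on $V$, and the coefficient of $z^u\dlog z$ in $s\omega$ is a unit in $K^\circ$. We divide $s$ by this unit.
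\end{proof}

\sss \label{sss:dom} Suppose that $V$ contains the vertices of an $n$-simplex in $\Omega$ on which $\psi=\log|z^u|$. If $\eps$ is small, then the bounds at these vertices imply that $s\omega/\dlog z$ is dominated by $z^u$ at the barycenter. This has the following consequence for Newton--Okounkov cones.

\begin{cor}\label{cor:ok}
Let $W$ be a framed chart. There is a point $p\in\Omega$ at which every $R_m$ has a basis dominated by distinct monomials. Let $\Gamma\subset M$ be the set of exponents of these monomials, and let $\mathfrak g$ be the closed convex cone that it spans. Then $\mathfrak g$ has non-empty interior, its slice of degree one is bounded, and $u-\alpha_W\in\Gamma$ for every $u\in M$ in the interior of $\mathfrak g$.
\end{cor}
\begin{proof}
For fixed $m$ the condition on $p$ is open, and it is dense by Gaussian elimination. So $p$ exists by Baire's theorem. The terms of a section that have maximal size at $p$ have exponents in $\Gamma$. As the $z_j$ are ratios of sections, $\Gamma$ generates $M$.

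If $u$ is interior to $\mathfrak g$, then $u\in\fc_W$ once we shrink $W$ around $p$. We may also assume that the chosen basis in degree $\deg u$ consists of units on $W$. By \eqref{sss:dom}, some section is dominated by $z^{u-\alpha_W}$ on an open subset of $\Omega$. Expanding it in the basis, we find that $u-\alpha_W\in\Gamma$. In particular, the interior of $\mathfrak g$ contains at most $\dim R_m=O(m^n)$ lattice points of degree $m$. So the slice has finite volume, and is therefore bounded.
\end{proof}

\section{Essential charts}

We will need an elementary fact on convex functions; compare \cite{KT}.

\begin{lemma}\label{lem:kt}
Let $b$ be a homogeneous convex function on an open convex cone in $\R^d$. Assume that, in each closed subcone, $b$ takes integral values at all sufficiently distant lattice points. Then $b$ is locally a maximum of finitely many integral linear forms.
\end{lemma}
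\begin{proof}
Suppose that $b$ is differentiable at $w_0$. For $e\in\Z^d$, the integers $b(w+e)-b(w)$ tend to $\la\nabla b(w_0),e\ra$ as the lattice point $w$ goes to infinity in the direction of $w_0$. So the gradients of $b$ are integral. They are locally bounded, and $b$ is locally their supremum.
\end{proof}

\sss For a toric chart $W$, let $\delta_W$ be the image of a generator under
$$H^n_c(\Omega,\Z)\to H^n_c(W,\Z)\to H^n(X^{\an},\Z).$$
Up to sign, this class does not change when we shrink $W$.

\begin{prop}\label{prop:ess}
\leavevmode
\begin{enumerate}
\item A toric chart $W$ is essential if and only if $\delta_W\neq0$.
\item The variety $X$ is maximally degenerate if and only if it has an essential chart.
\item At the rational points of the skeleton of an essential chart, $\|\omega\|$ attains its supremum over all divisorial points.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $W$ be essential. Write $z_j=t_j/t_0$ with sections $t_j$. After shrinking $W$ and perturbing the $t_j$, we may assume that they have no common zero. They define a finite flat morphism $X\to\mathbb P^n$ that identifies $W$ with an open subset $W_0$ of $\mathbb P^{n,\an}$. The trace maps the class $\delta_W\cdot\omega\in H^n(X^{\an},\omega_X)$ to the class in $H^n(\mathbb P^{n,\an},\omega_{\mathbb P^n})=K$ defined in the same way by $\omega|_{W_0}$. Compute this group with the cover by $n+1$ closed polydiscs that meet in a fiber of $r$. Up to sign, the class is represented by the restriction of $\omega$ to that fiber, so that it equals the constant coefficient of $\omega/\dlog z$. This coefficient is not zero, and hence $\delta_W\neq0$.

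Now suppose that $\alpha_W\neq0$. Take $p$, $\Gamma$ and $\mathfrak g$ as in Corollary \ref{cor:ok}. Write $\alpha_W=a\alpha$ with $\alpha$ primitive and $a\geq1$, and split $M=\Lambda\oplus\Z\alpha$. Over the interior of its projection to $\Lambda_\R$, the cone $\mathfrak g$ has the form $\{(w,t)\mid b(w)\leq t\leq b'(w)\}$, with $b$ convex and $b<b'$. If $w\in\Lambda$ and $b'(w)-b(w)>2$, the corollary gives $(w,\lfloor b(w)\rfloor+i-a)\in\Gamma$ for $i=1,2$. Thus $a=1$ and $b(w)\in\Z$. By Lemma \ref{lem:kt}, we can change the splitting so that $b=0$ on an open cone. Then $t\geq0$ on $\Gamma$ by convexity, and $\Gamma$ contains $(w,0)$ and $(w,1)$ for all distant lattice points $w$ of that cone.

We can therefore choose a section $s_0$, dominated at $p$ by a monomial with $t=0$, such that $R'=R[1/s_0]$ contains homogeneous elements $\zeta_0,\ldots,\zeta_n$ with the following properties. They are dominated by monomials at $p$ and have degrees $1,0,\ldots,0$. The first $n$ are units whose exponents form a basis of $\Lambda$, and $\zeta_n$ has exponent $\alpha$. After shrinking $W$ around $p$, the $\zeta_j$ are framed coordinates and $\Omega$ is a box $\Omega'\times(c',c)$. The $\zeta$-expansion of a homogeneous element of $R'$ involves no negative powers of $\zeta_n$. Otherwise, by subtracting finitely many terms, we would obtain an element of $R'$ whose largest terms at $p$ have $t<0$. So these expansions converge on $\trop^{-1}(\Omega')\times\{\log|\zeta_n|<c\}$, and they define an open immersion of this space into $X^{\an}$. Hence $\delta_W$ factors through $H^n_c(\Omega'\times[-\infty,c),\Z)=0$.

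(2) By (1), it suffices to show that the classes $\delta_W$ generate $H^n(X^{\an},\Z)$. Let $g_i$ be a basis of $R_1$, and put $\chi=\log\max|g_i|$. The continuous functions $\max(\log|s|_\chi,c)$, with $s$ a section and $c<0$, separate the points of $X^{\an}$. As in \cite{Pa}, it follows that $X^{\an}$ is the inverse limit of its images under finite tuples of these functions; we always include the $g_i$ among the sections. The images are compact polyhedra of dimension $\leq n$, by \cite{BG}. So $H^n(X^{\an},\Z)$ is generated by pullbacks of the classes of small balls in their $n$-cells. After shrinking such a ball, its preimage is open and closed in $(\trop\circ z)^{-1}(B)$, where $B\subset\R^n$ is convex and open and $z$ is a dominant tuple of functions $s/g_i^m$. Shrinking once more, it is a disjoint union of toric charts by Lemma \ref{lem:generic}.

(3) Scale $\omega$ so that $\|\omega\|=1$ on the skeleton of $W$. Shrink $W$ so that there is a point $u\in\fc_W\cap M$. Consider the sections $s$ with $|s|=|z^u|$ on some open subset of $\widetilde\Omega$; they exist by \eqref{sss:dom}. Let $v$ be a lifted divisorial point. The infimum of $|s(v)|$ over these sections is positive, because the coefficient of $z^u$ is a continuous linear form on a finite-dimensional space. For each such $s$, Theorem \ref{thm:ext} and \eqref{sss:dom} give another one $s'$ with $|s'(v)|\,\|\omega\|_v\leq e^\eps|s(v)|$. So $\|\omega\|_v\leq1$.
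\end{proof}

\sss From now on $X$ is maximally degenerate, and we scale $\omega$ so that the supremum of $\|\omega\|$ is $1$. A divisorial point is \emph{essential} if $\|\omega\|=1$ there. Let $S$ be the closure of the union of the skeleta of all essential charts. Then $S\subset\Sk(X)$, and we will prove equality in Corollary \ref{cor:sk}.

By a theorem of Hrushovski and Loeser, $X^{\an}$ has a strong deformation retraction onto a compact subset $\Upsilon$ that consists of valuations on $F$, and whose points are separated by the absolute values of finitely many rational functions. See \cite[11.1.1 and Ch.~14]{HL}, and \cite[\S2]{DHLY} for this form of the statement. Replacing $L$ by a power, we find sections $g_0,\ldots,g_N$ that span $R_1$ and such that $\ell=(\log|g_i/g_0|)_i$ embeds $\Upsilon$ in $\R^{N+1}$.

\begin{prop}\label{prop:poly}
We have $S\subset\Upsilon$, and $\ell$ identifies $S$ with a finite complex of rational polytopes, pure of dimension $n$, with the following properties.
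\begin{enumerate}
\item The interior of each $n$-cell $\tau$ is the skeleton of an essential chart $W_\tau$ on which the $g_i$ do not vanish. We frame it by $g_0$.
\item For each $\tau$ and $m$, there is a finite set $I\subset M$ such that $|s(y)|=\max_{u\in I}|a_u|e^{\la y,u\ra}$ for all $s=\sum a_uz^u\in R_m$ and all lifted points $y$ of $\tau$.
\item All the rational points of $S$ are essential.
\end{enumerate}
\end{prop}
\begin{proof}
Let $W$ be essential, and suppose that a closed ball $\Omega_1\subset\Omega$ misses $\Upsilon$. No point $x$ of the compact set $\Upsilon\cap r^{-1}(\Omega_1)$ is a Gauss point. So $|f(x)|<|f(r(x))|$ for some Laurent polynomial $f$. This condition is open in $x$, and it implies that $f$ is not dominated by a monomial at $r(x)$. Thus $r$ maps this compact set into finitely many hyperplanes, and we can shrink $W$ so that it misses $\Upsilon$. Then $\delta_W$ vanishes on $\Upsilon$, so that $\delta_W=0$. This contradicts Proposition \ref{prop:ess}, and therefore $S\subset\Upsilon$.

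Apply Lemma \ref{lem:generic} to $U=\{\prod g_i\neq0\}$ and to every dominant $n$-tuple of functions $g_i/g_0$. We obtain finitely many charts $W_j$, whose skeleta $\Omega_j$ are open rational polyhedra. Let $\Omega$ be the skeleton of an essential chart. Each non-empty open subset of $\Omega$ contains a ball on which $\ell$ is affine. Since $\ell$ is injective, some $n$-tuple has independent exponents there, and it sends the ball to Gauss points of the torus. A smaller ball then lies in one of the charts $W_j$ attached to this tuple. The only points of $W_j$ above Gauss points are those of $\Omega_j$. So the ball is open in $\Omega_j$, and $W_j$ is essential because $\|\omega\|$ is constant on it. Hence $S$ is a finite union of closures of sets $\Omega_j$. Subdividing $\ell(S)$ by a rational hyperplane arrangement gives (1).

The functions $s/g_0^m$, for $s\in R_m$, satisfy polynomial equations over $K[z]$ of bounded degree in all the variables. At each point, two terms of such an equation have the same size. So only finitely many monomials can dominate an element of $R_m$ in the interior of $\tau$, and (2) follows by continuity.

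A rational point $v\in\tau$ is divisorial, since it lies above a rational Gauss point. Write $\omega=f\,\dlog t$ as in the definition of $\|\omega\|_v$. At the rational points $y$ in the interior of $\tau$, Laurent expansions show that $\|\dlog t\|_y\leq1$, so that $|f(y)|\geq1$. Letting $y$ tend to $v$ proves (3).
\end{proof}

\section{Minimal sections and continuation of charts}

\sss In this section, $W$ is a framed essential chart, and $S^+$ is the union of $S$ and a fixed finite set of essential points.

\begin{prop}\label{prop:theta}
For each $u\in\fc_W\cap M$, there is a section $\theta_u$ with $|\theta_u|=|z^u|$ on $\widetilde\Omega$ and with the following property. If a $\Q$-section $\psi$ equals $\log|z^u|$ on a non-empty open subset of $\widetilde\Omega$, then $\log|\theta_u|\leq\psi$ on $S^+$.
\end{prop}
\begin{proof}
Let $m=\deg u$, and let $\lambda(s)$ be the coefficient of $z^u\dlog z$ in $s\omega$. If $\lambda(s)=1$, then $|s|\geq|z^u|$ on $\widetilde\Omega$. By Proposition \ref{prop:poly}, there are finitely many linear forms $\lambda_i$ on $R_m$ such that the norm at each lifted point of $S^+$ has the form $\max_iw_i|\lambda_i|$, with $w_i\geq0$.

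There is a finite subset $\mathcal C$ of the hyperplane $\{\lambda=1\}$ that contains a minimizer of every norm of this form. Indeed, for given weights, a maximal weighted minor yields a set of indices $I$ such that $(\lambda_i)_{i\in I}$ maps $\ker\lambda$ isometrically onto the weighted space $K^I$. The unique $s_I$ with $\lambda(s_I)=1$ and $\lambda_i(s_I)=0$ for $i\in I$ is a minimizer, because $\|s-s_I\|=\max_Iw_i|\lambda_i(s)|\leq\|s\|$ whenever $\lambda(s)=1$. There are only finitely many sets $I$.

Let $\Delta\subset\Omega$ be an $n$-simplex with rational vertices. Let $\mathcal C_\Delta$ be the set of $s\in\mathcal C$ with $|s|=|z^u|$ on $\Delta$. We claim that, if a $\Q$-section $\psi$ equals $\log|z^u|$ on $\Delta$, then some $s\in\mathcal C_\Delta$ satisfies $\log|s|\leq\psi$ on $S^+$. Let $V\subset S^+$ be a finite set of essential points that contains the vertices of $\Delta$. By Theorem \ref{thm:ext}, the norm $\max_V|s(v)|e^{-\psi(v)}$ has infimum $\leq1$ on $\{\lambda=1\}$. So some element of $\mathcal C$ has norm $\leq1$, and it lies in $\mathcal C_\Delta$ by convexity. As $\mathcal C$ is finite, one element works for all $V$. The claim follows because essential points are dense in $S^+$.

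Since $u\in\fc_W$, there is a $\Q$-section $\psi_0$ that equals $\log|z^u|$ on all of $\widetilde\Omega$. So $\mathcal C_\Delta$ is not empty. Choose $\theta\in\mathcal C_\Delta$ such that $|\theta|$ is minimal for the pointwise order on $S^+$. For $\psi$ as in the claim, apply the claim to $(1-t)\log|\theta|+t\psi$ for rational $t\in(0,1)$. The same $s\in\mathcal C_\Delta$ works for a sequence of values $t\to0$. Then $|s|\leq|\theta|$, and so $|s|=|\theta|$ by minimality. Thus $\log|\theta|\leq(1-t)\log|\theta|+t\psi$, that is, $\log|\theta|\leq\psi$.

Taking $\psi=\psi_0$ gives $|\theta|=|z^u|$ on $\widetilde\Omega$. The sections obtained from two simplices therefore bound each other on $S^+$, and $\theta_u=\theta$ has the required property.
\end{proof}

\sss We scale $\theta_u$ so that its coefficient of $z^u$ is $1$. For a lifted point $v$ of $S^+$, put $c_v(u)=\log|\theta_u(v)|$. The proposition gives $c_v(\sum\beta_ju_j)\leq\sum\beta_jc_v(u_j)$ for $\beta_j\in\Q_{>0}$. So $c_v$ extends to a homogeneous convex function on $\fc_W$.

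\begin{cor}\label{cor:indep}
Let $s=\sum_{u\in I}b_u\theta_u+s'$ in $R_m$. Suppose that, at some $p\in\widetilde\Omega$, we have $|s'(p)|<|b_u\theta_u(p)|$ for all $u\in I$. Then $|b_u\theta_u|\leq|s|$ on $S^+$ for all $u\in I$.
\end{cor}
\begin{proof}
Move $p$ slightly so that the numbers $|b_u\theta_u(p)|$ become distinct. For the largest one we have $|s|=|b_uz^u|$ near $p$, so that $|b_u\theta_u|\leq|s|$ on $S^+$. Subtract this term and repeat.
\end{proof}

\sss We now show that the chart can be continued towards $v$ as soon as $c_v$ is almost linear on some cone. Rescale the coordinates so that $\widetilde\Omega$ contains a cube $[-\gamma,\gamma]^{n+1}$. Let $|e|$ be the $\ell^1$-norm on $M_\R$. For $s=\sum a_ez^e$, let $\|s\|=\max_e|a_e|\exp(\gamma|e|)$ be the maximum of $|s|$ on the cube.

\begin{prop}\label{prop:long}
Let $\fc\subset\fc_W$ be an open convex cone that contains lattice points $u,u+e_0,\ldots,u+e_n$, and put $\zeta_j=\theta_{u+e_j}/\theta_u$. Let $V$ be a set of lifted points of $S^+$, and let $\eta\geq0$. Suppose that for each $v\in V$ there is $p_v\in\R^{n+1}$ such that $c_v-\la p_v,\cdot\ra$ vanishes at $u$ and is $\eta$-Lipschitz on $\fc$. Let $t\in(0,1]$ satisfy $3\eta t\leq\gamma(1-t)$.
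\begin{enumerate}
\item The expansion $s=\sum a_e\zeta^e$ of any section on $W$ satisfies
$$|a_e|\exp\la tp_v,e\ra\leq\|s\|^{1-t}|s(v)|^t\qquad(e\in M,\ v\in V).$$
\item The $\zeta_j$ are coordinates on a framed essential chart containing $W$, whose lifted skeleton is the interior of the convex hull of $\widetilde\Omega$ and the points $tp_v$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $v$ and write $p=p_v$. Let $G_0$ be the set of $M\times M$ matrices $1+E$ over $K$ with
$$|E_{e,e+d}|\leq\exp(-\gamma\max(1,|d|))\qquad(e,d\in M).$$
It is a group, stable under simultaneous translation of the two indices. Let $G$ be the set of sequences $(1+E^{(k)})_{k\geq1}$ in $G_0$ such that
$$\limsup_k|E^{(k)}_{e,e+d}|\leq\exp(-\la tp,d\ra)\qquad(e,d\in M).$$
This is a group as well, because each entry of a product or of a Neumann series is approximated by finite sums, uniformly in $k$.

For $k\geq1$ and $e\in M$, put $\vartheta_e=\theta_{ku+e}/\theta_{ku}$ if $ku+e\in\fc$, and $\vartheta_e=z^e$ otherwise. Since $|\theta_w|=|z^w|$ on the cube, the matrix that expresses the $\vartheta_e$ in terms of monomials lies in $G_0$. So the $\vartheta_e$ form an orthonormal basis of the algebra of Laurent series that converge over the point $0$. For a section $s$ and $e\in M$, write
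$$s\vartheta_e=\sum_{e'}b_{e,e'}\vartheta_{e'}.$$
The coefficients depend on $k$, and they satisfy $|b_{e,e'}|\leq\|s\|\exp(-\gamma|e'-e|)$.

Put $h=c_v-\la p,\cdot\ra$. For large $k$, the sequence $h(ku+e)$ is non-increasing by subadditivity, and it is bounded by the Lipschitz condition. Its limit $h_\infty(e)$ is $\eta$-Lipschitz and invariant under translation by $u$. We claim that
\begin{equation}\label{eq:b}
\limsup_k|b_{e,e'}|\leq|s(v)|\exp\big(-\la p,e'-e\ra+h_\infty(e)-h_\infty(e')\big).
\end{equation}
Fix $e$ and $\delta>0$. The set $I$ of all $e'$ with $|b_{e,e'}|>\delta$ is bounded independently of $k$. For large $k$ we thus have $s\theta_{ku+e}=\sum_Ib_{e,e'}\theta_{ku+e'}+s'$, with $|s'(0)|\leq\delta$. By Corollary \ref{cor:indep}, every $e'\in I$ satisfies $|b_{e,e'}|\leq|s(v)|\exp(c_v(ku+e)-c_v(ku+e'))$. Letting $k\to\infty$ and then $\delta\to0$ gives \eqref{eq:b}.

Take $s=\theta_w$, where $w$ is $u$ or $u+e_j$. The matrix $(b_{e,e'+w})_{e,e'}$ lies in $G_0$. For $e'=e+w+d$ with $d\neq0$, the right hand side of \eqref{eq:b} is at most $\exp(-\la p,d\ra+3\eta|d|)$. The geometric mean of this bound and of $\exp(-\gamma|d|)$, with weights $t$ and $1-t$, is at most $\exp(-\la tp,d\ra)$. So multiplication by $\theta_w$ is the translation by $w$ composed with an element of $G$. It follows that multiplication by $\zeta^e$ is the translation by $e$ composed with an element of $G$. Applying it to $\vartheta_0=1$, we find that $\zeta^e=\sum_{e'}U_{e,e'}\vartheta_{e'}$ with $U\in G$.

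For an arbitrary section $s$, the same interpolation gives
$$\limsup_k|b_{0,e}|\leq\|s\|^{1-t}|s(v)|^t\exp(-\la tp,e\ra).$$
The row vector $(a_e)$ equals $(b_{0,e})\,U^{-1}$ and does not depend on $k$. This proves (1). For $s=\theta_u$, the same computation gives $|a_u|=1$ and $|a_{u+d}|\leq\exp(-\la tp,d\ra)$.

Consequently, the $\zeta$-expansions of all sections converge over the interior $\R\times\Omega'$ of the convex hull in (2), and the expansion of $\theta_u$ is a unit there. They define a morphism $\trop^{-1}(\Omega')\to\{\theta_u\neq0\}^{\an}$ that is a right inverse of $(\zeta_1,\ldots,\zeta_n)$, and hence an open immersion. The resulting chart contains $W$, so that it is essential.
\end{proof}

\section{Construction of the retraction}

\sss Let $V$ be a non-empty finite set of lifted essential points. Let $I\colon\R^V\to\R$ be convex and non-decreasing, with $I(f+c)=I(f)+c$ for all constants $c$. Consider the envelope
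$$H_I=\sup\Big\{\tfrac1m\log|s|-I\big(\tfrac1m\log|s|\big)\ \Big|\ m\geq1,\ 0\neq s\in R_m\Big\}.$$
If $I$ is integration against a probability measure $\mu$ on $V$, we write $H_\mu$. Thus $H_\mu(x)\leq0$ means that $\log|s(x)|\leq\int\log|s|\,d\mu$ for all sections $s$. The next lemma is Demailly's approximation argument, with Theorem \ref{thm:ext} in place of the Ohsawa--Takegoshi theorem; compare \cite{BFJ,GJKM}.

\begin{lemma}\label{lem:cont}
The envelope $H_I$ is a uniform limit of Fubini--Study metrics.
\end{lemma}
\begin{proof}
Translating $I$, we may lift all points so that $\max|g_i|=1$. Let $H_m$ be the supremum over the sections of degree $m$. It is a supremum of functions $\frac1m\log|s|$ over a bounded subset that spans $R_m$, and hence a uniform limit of Fubini--Study metrics.

Let $\xi\in X(K)$. Choose $t_0=g_i$ with $|t_0(\xi)|=1$. Among the differences $g_j-(g_j/t_0)(\xi)\,t_0$, choose $t_1,\ldots,t_n$ such that the functions $z_j=t_j/t_0$ satisfy $|dz_1\wedge\cdots\wedge dz_n/\omega|(\xi)\geq e^{-C}$. Since the $g_i$ embed $X$ and $X^{\an}$ is compact, we can take $C$ independent of $\xi$. We have $|t_j|\leq1$ everywhere. A small polydisc around $\xi$, minus the coordinate hyperplanes, is a toric chart framed by $t_0$.

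Let $s\in R_d$ satisfy $|s(\xi)|=1$, and put $f=\frac1d\log|s|$ and $m'=m+n+1$. Apply Theorem \ref{thm:ext} to $u=(m',1,\ldots,1)$ and $\psi=mf+\log|t_0\cdots t_n|$. We obtain $s'\in R_{m'}$ with $\log|s'(\xi)|\geq-C$ and $\log|s'|\leq mf+1$ on $V$. By the convexity of $I$, we get $m'H_{m'}(\xi)\geq-mI(f)-C'$, where $C'$ does not depend on $\xi$, $s$ or $m$. Thus
$$mH_I\leq m'H_{m'}+C'$$
on $X(K)$. This inequality extends to $X^{\an}$, because $X(K)$ is dense and $H_I$ is lower semicontinuous. So $H_I$ is bounded. As $H_{m'}\leq H_I$, it is the uniform limit of the $H_{m'}$.
\end{proof}

\sss Fix an $n$-cell $\tau$. Let $S_\tau\subset S$ be the closure of the union of the skeleta of essential charts that meet the interior of $\tau$.

\begin{prop}\label{prop:hull}
Let $\mu$ be a probability measure on $V$. For every section $g$, the function $|g|_{H_\mu}$ on $X^{\an}$ attains its maximum on $S_\tau$.
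\end{prop}
\begin{proof}
Write $H=H_\mu$ and $\nu(s)=\max_{S_\tau}|s|_H$, and take $S^+=S\cup V$. By Lemma \ref{lem:cont}, it suffices to prove that $|g(\xi)|\leq\nu(g)$ for a divisorial point $\xi$, lifted so that $H(\xi)=0$. Let $\eps>0$. We first construct, for large $m$, a subspace $E_m\subset R_m$ of codimension at most $2\eps m^n$ such that
\begin{equation}\label{eq:E}
|s(\xi)|\leq e^{2\eps m}\nu(s)\qquad(s\in E_m).
\end{equation}

Apply Corollary \ref{cor:ok} to $W_\tau$. As a chart $W\subset W_\tau$ shrinks around $p$, the cone $\fc_W$ exhausts the interior of $\mathfrak g$. So we can choose $W$ such that $\fc_W$ contains at least $\dim R_m-\eps m^n$ lattice points of degree $m$, for large $m$. Normalize its coordinates as for Proposition \ref{prop:long}, and let $C$ be an upper bound for $H$ on the cube.

Let $u_0\in\fc_W$ be a point where all the $c_v$, $v\in V$, are differentiable. Take $t<1$ close to $1$, and then a small $\eta>0$ with $3\eta t<\gamma(1-t)$. The hypotheses of Proposition \ref{prop:long} hold for a small cone $\fc$ around $u_0$, a distant lattice point $u\in\fc$, and subgradients $p_v$ of $c_v$ at $u$. They also hold for a slightly larger $t$. Therefore $y=t\int p_v\,d\mu$ is a point of the lifted skeleton of an essential chart containing $W$, and so a lifted point of $S_\tau$. The estimate in that proposition gives $H(y)\leq(1-t)C$. For $w\in\fc\cap M$, the coefficient of $\zeta^w$ in $\theta_w$ has absolute value $1$. If $1-t$ and $\eta$ are small enough, we thus have $H(y)\leq\eps$ and
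$$\log|\theta_w(y)|\geq\la y,w\ra\geq\int c_v(w)\,d\mu-\eps\deg w\geq\log|\theta_w(\xi)|-\eps\deg w.$$
So the inequality \eqref{eq:E} holds for each $\theta_w$ with $w\in\fc\cap M$.

Convex functions are differentiable almost everywhere. Hence finitely many of the cones $\fc$ together contain at least $\dim R_m-2\eps m^n$ lattice points $w$ of degree $m$, for large $m$. Let $E_m$ be the span of the corresponding $\theta_w$. By Corollary \ref{cor:indep}, we have $\nu(\sum b_w\theta_w)=\max_w\nu(b_w\theta_w)$. This proves \eqref{eq:E}.

Replacing $g$ by a power, we can find sections $f_0,\ldots,f_n$ of the same degree $d$ as $g$ such that the $f_i/f_0$ have algebraically independent residues at $\xi$. There is a constant $C_1$ such that $\nu(Q)\leq C_1^j|Q(\xi)|$ for every form $Q$ of degree $j$ in the $f_i$. Fix a rational $\delta>0$, and put $j=\delta l$ for a large divisible integer $l$. The products $g^lQ$ form a subspace of $R_{d(l+j)}$ of dimension at least $j^n/n!$. If $\eps$ is small in terms of $\delta$, this subspace meets $E_{d(l+j)}$ non-trivially. Then \eqref{eq:E} gives
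$$|g(\xi)|\leq e^{2\eps d(1+\delta)}\,C_1^{\delta}\,\nu(g).$$
We conclude by letting $\eps\to0$ and then $\delta\to0$.
\end{proof}

\begin{cor}\label{cor:sk}
We have $\Sk(X)=S=S_\tau$.
\end{cor}
\begin{proof}
Let $v$ be a lifted essential point, and let $H$ be the envelope for the Dirac mass at $v$. Then $H(v)=0$, and $|s|_H\leq|s(v)|$ everywhere. By Proposition \ref{prop:hull}, the closed set $Y_s=\{y\in S_\tau\mid|s(y)|_H=|s(v)|\}$ is non-empty for each section $s$. Since $Y_{ss'}=Y_s\cap Y_{s'}$, these sets have a common point. It defines the same valuation on $F$ as $v$, so that $v\in S_\tau$.
\end{proof}

\sss \label{sss:phi} Choose positive real numbers $a_0,\ldots,a_N$ with sum $1$ that are linearly independent over $\Q$, and let $\kappa>0$. Put
$$\Phi(x_0,\ldots,x_N)=\frac1\kappa\log\sum_ia_ie^{\kappa x_i},\qquad\varphi_0=\Phi(\log|g_0|,\ldots,\log|g_N|).$$
The function $\Phi$ is increasing, and it is strictly convex on $\{x_0=0\}$. For a probability vector $w$, we have
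$$\psi_w:=\sum_iw_i\log|g_i|-\frac1\kappa\sum_iw_i\log\frac{w_i}{a_i}\leq\varphi_0.$$
Equality holds at $y\in S$ for the vector $w(y)$ proportional to $(a_i|g_i(y)|^\kappa)_i$.

Let $\varphi$ be the supremum of the functions $\frac1m\log|s|$, with $s\in R_m$ and $m\geq1$, that are bounded by $\varphi_0$ on $S$. Using $\psi_w$ for rational $w$, we see that $\varphi=\varphi_0$ on $S$. Let $V$ be the vertex set of a fine triangulation of the cells of $S$, with rational vertices, and put $I(f)=\max_V(f-\varphi_0)$. Since $\log|s/g_0^m|$ is convex on each cell, $H_I$ is uniformly close to $\varphi$. So $\varphi$ is a uniform limit of Fubini--Study metrics, by Lemma \ref{lem:cont}.

\begin{theorem}\label{thm:rho}
For every $x\in X^{\an}$, there is a unique point $\rho(x)\in S$ such that $|s(x)|_\varphi\leq|s(\rho(x))|_\varphi$ for all sections $s$. The map $\rho$ is a continuous retraction. If $T\subset S$ is closed and non-empty and $\rho(x)\notin T$, then some section satisfies $|s(x)|_\varphi>\max_T|s|_\varphi$.
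\end{theorem}
\begin{proof}
We use Jensen measures, as in the theory of uniform algebras. Let $J(x)$ be the convex set of probability measures $\mu$ on $S$ such that $\log|s(x)|_\varphi\leq\int\log|s|_\varphi\,d\mu$ for all sections $s$. Let $T\subset S$ be closed and non-empty. The functions $\log|s|_\varphi-\log|s(x)|_\varphi$ with $s(x)\neq0$ are continuous on $T$ and stable under addition. By the Hahn--Banach theorem, either one of them is negative on $T$, or $J(x)$ contains a measure supported on $T$. For $T=S$, the definition of $\varphi$ rules out the first case. So $J(x)$ is not empty.

We show that every $\mu\in J(x)$ is a Dirac mass. Lift $S$ so that $|g_0|=1$, and lift $x$ so that $\varphi(x)=\int\Phi(\ell)\,d\mu$. Triangulate the cells of $S$ without adding vertices, and distribute $\mu$ over the vertices by barycentric coordinates. The resulting measure $\mu'$ satisfies $\int\ell\,d\mu'=\int\ell\,d\mu$. By convexity, it also satisfies
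$$\log|s(x)|\leq\int\log|s|\,d\mu\leq\int\log|s|\,d\mu'.$$
So $H_{\mu'}(x)\leq0$. At any lifted point where $H_{\mu'}=0$, we have $\log|g_i|\leq\int\ell_i\,d\mu$. Hence $\varphi_0\leq H_{\mu'}+\Phi(\int\ell\,d\mu)$. Proposition \ref{prop:hull} now gives $\varphi\leq H_{\mu'}+\Phi(\int\ell\,d\mu)$ on $X^{\an}$. Evaluating at $x$, we obtain
$$\int\Phi(\ell)\,d\mu\leq\Phi\Big(\int\ell\,d\mu\Big).$$
Since $\Phi$ is strictly convex and $\ell$ is injective, $\mu$ is a Dirac mass.

Being convex, $J(x)$ consists of a single Dirac mass. This defines $\rho(x)$, and the alternative in the first paragraph gives the last assertion. Clearly $\rho$ is the identity on $S$. Its graph is closed because $\varphi$ is continuous, so that $\rho$ is continuous.
\end{proof}

\section{The fibration in codimension one}

\begin{theorem}\label{thm:main}
Let $K$ be an algebraically closed complete non-archimedean field. Let $X$ be a smooth connected projective $K$-variety of dimension $n$ with trivial canonical bundle, such that $H^n(X^{\an},\Z)\neq0$.
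\begin{enumerate}
\item The essential skeleton $\Sk(X)$ has a finite decomposition into rational polytopes that makes it a closed pseudomanifold of dimension $n$.
\item Let $Z$ be the union of the cells of codimension $\geq2$. There is a continuous retraction $\rho\colon X^{\an}\to\Sk(X)$ that is an $n$-dimensional affinoid torus fibration over $\Sk(X)\setminus Z$. The induced integral affine structure is compatible with the piecewise integral affine structure defined by the functions $\log|f|$, $f\in K(X)^*$.
\item Suppose that $X$ is defined over a complete field $K_0$ whose completed algebraic closure is $K$. Then $\rho$ descends to a retraction over a finite extension of $K_0$, and this retraction is an affinoid torus fibration over $\Sk(X)\setminus Z$.
\end{enumerate}
\end{theorem}

We will show that the retraction of Theorem \ref{thm:rho} has these properties if $\kappa$ is small. On every framed essential chart we have $\varphi\leq\varphi_0\circ r$. The following lemma reduces us to the reverse inequality.

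\begin{lemma}\label{lem:crit}
Let $W$ be a framed essential chart on which $\varphi=\varphi_0\circ r$. Then $\Omega$ is open in $S$, we have $\rho^{-1}(\Omega)=W$, and $\rho=r$ on $W$.
\end{lemma}
\begin{proof}
The inequality $|s(x)|\leq|s(r(x))|$ shows that $\rho=r$ on $W$. So $\Omega=S\cap W$ is open in $S$. Since $r$ is proper, $W$ is closed in $\rho^{-1}(\Omega)$. Its complement $W'$ in $\rho^{-1}(\Omega)$ is open and misses $S$, and the boundary of $W'$ lies over $T=S\setminus\Omega$.

Suppose that $x\in W'$. By Theorem \ref{thm:rho}, there is $s\in R_m$ with $|s(x)|_\varphi>1$ and $|s|_\varphi<1$ on $\rho^{-1}(T)$. Choose a Fubini--Study metric $\chi_0\leq\varphi$ such that $\frac1m\log|s|<\chi_0$ on $\rho^{-1}(T)$. Define $\chi$ to be $\max(\chi_0,\frac1m\log|s|)$ on $W'$ and $\chi_0$ elsewhere. Near every point, $\chi$ agrees with one of two Fubini--Study metrics. Semipositivity of piecewise $\Q$-linear metrics is a local property \cite[\S6]{GK}, so that $\chi$ comes from a nef model. As $L$ is ample, $\chi$ is then a uniform limit of Fubini--Study metrics \cite[\S7]{BE}. Since $\chi\leq\varphi_0$ on $S$, it follows that $\chi\leq\varphi$. This is false at $x$, and so $W'$ is empty.
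\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the decomposition of $S=\Sk(X)$ from Proposition \ref{prop:poly}, and we lift $S$ so that $|g_0|=1$.

Let $\tau$ be an $n$-cell. The $g_i$ do not vanish on $W_\tau$, so that $\psi_w=\psi_w\circ r$ there. Since $\varphi\geq\psi_w$ for all $w$, Lemma \ref{lem:crit} applies to $W_\tau$. Thus $\rho$ is an affinoid torus fibration over the open $n$-cells.

Let $\sigma$ be an $(n-1)$-cell, and let $\tau$ be an $n$-cell that contains it. If $\tau$ were the only one, the class of its interior in $H^n(S,\Z)$ would vanish. But the pullback of this class by $\rho$ is $\delta_{W_\tau}\neq0$. So $\sigma$ lies in a second $n$-cell $\tau'$. We will continue the chart $W=W_\tau$ across $\sigma$, using its coordinates to identify $\tau$ with a polytope in $\{0\}\times\R^n$.

Choose an affine projection $\pi$, with rational linear part, from $\tau'$ to the affine hull of $\sigma$. Choose an affine function $\lambda$ on $\tau'$, with rational slope, that vanishes on $\sigma$ and is positive elsewhere. For $u\in\fc_W\cap M$, the function $y\mapsto c_y(u)-\la\pi(y),u\ra$ on $\tau'$ vanishes on $\sigma$. By Proposition \ref{prop:poly}, it is a maximum of finitely many affine functions, whose slopes have denominators bounded independently of $u$. So it equals a multiple $d(u)\lambda$ on a polytope $\tau'_u$ that is a neighbourhood in $\tau'$ of the relative interior of $\sigma$. After rescaling $\lambda$, all the $d(u)$ are integers. The function $d$ is homogeneous and convex, because each $c_y$ is.

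The exponents $u_i$ of the $g_i$ on $W$ span $M_\R$, since $\ell$ is injective on $\tau$. So the point $\sum a_iu_i$ lies in $\fc_W$, and no non-zero integral linear form vanishes on it. By Lemma \ref{lem:kt}, this point lies in an open simplicial cone $\fc$, spanned by lattice points of $\fc_W$, on whose closure $d$ is linear. We regard this linear form as a vector $d\in\R^{n+1}$. Let $\tau''$ be the intersection of the polytopes $\tau'_u$, where $u$ runs through the generators of $\fc$ and their sum. Put $p_y=\pi(y)+\lambda(y)d$ for $y\in\tau''$, and $p_y=y$ for $y\in\tau$. The convex function $c_y-\la p_y,\cdot\ra$ vanishes at the generators of $\fc$ and at an interior point. Therefore
\begin{equation}\label{eq:lin}
c_y=\la p_y,\cdot\ra\ \text{ on }\fc,\qquad\text{for all }y\in\tau\cup\tau''.
\end{equation}

Apply Proposition \ref{prop:long} with $V=\tau\cup\tau''$, $\eta=0$ and $t=1$. We obtain a chart with coordinates $\zeta$, and the inequality
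$$|s|_{p_y}:=\sup_e|a_e|\exp\la p_y,e\ra\leq|s(y)|$$
for every section $s=\sum a_e\zeta^e$ and every $y\in V$. We claim that equality holds. The left hand side is multiplicative, because it is a limit of Gauss norms along a segment. By \eqref{eq:lin}, both sides agree on the numerators and the denominator of the $\zeta_j$. So the inequality extends to the ring $R'$ obtained from $R$ by inverting these sections. It is an equality for homogeneous Laurent polynomials in $\zeta$, by the ultrametric inequality. Every non-zero homogeneous element of $R'$ divides such a non-zero polynomial, because $F$ is algebraic over $K(\zeta_1,\ldots,\zeta_n)$. The claim follows by multiplicativity.

Thus $y$ is determined by the image of $p_y$ in $\R^n$. So the affine image of $\tau''$ in $\R^n$ is an $n$-dimensional polytope, on the side of $\sigma$ opposite to $\tau$. The union of these two polytopes contains a convex bipyramid with base $\sigma$. Let $W_\sigma$ be the part of the new chart that lies over the interior $\Omega_\sigma$ of this bipyramid. By the claim, its skeleton is a subset of $\tau\cup\tau''$ that contains the relative interior of $\sigma$.

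The cones $\fc$ do not depend on $\kappa$, and $w(y)$ tends to $(a_i)_i$ uniformly on $S$ as $\kappa\to0$. We fix $\kappa$ so small that $\sum w_i(y)u_i\in\fc$ for all $y\in S$ and for each of the finitely many cells $\sigma$. Let us check the hypothesis of Lemma \ref{lem:crit} at a lifted point $x$ of $W_\sigma$, with $y=r(x)$. If $y\notin\sigma$, then the $\log|g_i|$ are affine near $y$, and we argue as for $W_\tau$. Suppose that $y\in\sigma$. Take a rational probability vector $w$ close to $w(y)$, and an integer $m>0$ such that $u=m\sum w_iu_i$ lies in $\fc\cap M$. By Proposition \ref{prop:theta}, there is a constant $c$ such that $\frac1m\log|\theta_u|+c\leq\psi_w$ on $S$, with equality on $\tau$. By \eqref{eq:lin}, the section $\theta_u$ does not vanish on $W_\sigma$. Hence
$$\varphi(x)\geq\tfrac1m\log|\theta_u(x)|+c=\tfrac1m\log|\theta_u(y)|+c=\psi_w(y).$$
Letting $w$ tend to $w(y)$, we get $\varphi(x)\geq\varphi_0(y)$, as required.

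By Lemma \ref{lem:crit}, the charts $W_\tau$ and $W_\sigma$ trivialize $\rho$ over an open cover of $S\setminus Z$. Their affine coordinates have the form $\log|f|$ with $f\in F^*$, and every such function is piecewise integral affine in these coordinates. This proves (2).

Since $\Omega_\sigma$ is open in $S$, each $(n-1)$-cell lies in exactly two $n$-cells. By Corollary \ref{cor:sk}, any two open $n$-cells meet the skeleton $\Omega$ of a common essential chart. The set $\Omega\setminus Z$ is connected, because $Z$ is closed and has dimension $\leq n-2$. So $S\setminus Z$ is connected, which proves (1).

Finally, we prove (3). We may take $L$ to be defined over $K_0$. Each of the finitely many charts $W_\tau$ and $W_\sigma$ has coordinates $\theta_{u+e_j}/\theta_u$ that are ratios of sections without zeros on the chart. If $s'$ is close enough to a section $s$, then $|s'-s|<|s|$ on $S$. So we can replace these sections and the $g_i$ by sections defined over a finite extension $K_1$ of $K_0$, without changing the charts, $\ell|_S$ or $\varphi_0|_S$. The absolute Galois group of $K_1$ preserves $\Sk(X)$ and $\ell$, and hence fixes $S$ pointwise. It also preserves $\varphi$, so that $\rho$ is invariant and descends to the analytification over $K_1$. The coordinates define morphisms to the torus over $K_1$. They are trivializations because they become so over $K$.
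\end{proof}

\begin{remark}\label{rem:ss}
The extension in (3) cannot be avoided in general, as a non-split Tate curve shows. It is not needed if $K_0$ is discretely valued with algebraically closed residue field and $X$ has a semistable snc-model over $K_0^\circ$. Indeed, we can then take for $\Upsilon$ the skeleton of this model \cite{Be99}. The Galois group fixes it pointwise, so that $\rho$ descends to $K_0$. The open $n$-faces of $\Upsilon$ are skeleta of toric charts defined over $K_0$, and we may choose the $W_\tau$ inside them and $g_0$ over $K_0$. The linear forms in the proof of Proposition \ref{prop:theta}, for $S^+=S$, are then defined over $K_0$. So are the set $\mathcal C$ and the sections $\theta_u$.

If $X$ is maximally degenerate in the sense of \cite{NXY}, then the weight function of $\omega$ is constant on some $n$-face of such a model, and the corresponding chart is essential. So Theorem \ref{thm:main} applies to these varieties, without extension of the base field.
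\end{remark}

\end{document}
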